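\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb}
\usepackage{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Tail expansions for the stochastic Burgers equation:\\
the instanton laws for the velocity gradient}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Instanton calculations from the 1990s predict that the stationary velocity
gradient of the randomly forced viscous Burgers equation has a right tail
$\exp(-ca^{3})$ and a left tail $\exp(-ca^{3/2})$. We prove both laws on the
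circle, for every positive viscosity and every smooth, homogeneous,
white-in-time force. Following an idea of Deuschel, Friz, Jacquier and
Violante, we rescale the tail problem to a small noise problem. This also
yields the second exponential constant of the right tail and, for forces
dominated by their first mode, the constant of the left tail in closed form.
\end{abstract}

\section{Introduction}

Consider the Burgers equation on the circle $\T=\R/2\pi\mathbb{Z}$,
\begin{equation}
du=(\nu u_{xx}-uu_{x})\,dt+d\eta ,\qquad \int_{\T}u\,dx=0,  \label{SBE}
\end{equation}
with viscosity $\nu>0$ and a centred Gaussian force of covariance
$d\langle \eta(\cdot,x),\eta(\cdot,y)\rangle_t=\chi(x-y)\,dt$, where $\chi$ is
smooth. This is the standard one-dimensional model of turbulence
\cite{BeK,BK}. Its stationary state consists of gentle ramps separated by steep
fronts, so that the law of the gradient $u_x=u_x(0,0)$ is strongly asymmetric.
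We are interested in the two tails of this law. Set
\[
B=-\tfrac12\chi''(0),\qquad D=\chi''''(0).
\]

Our motivation comes from two predictions in the physics literature. Polyakov
\cite{Po} and Gurarie--Migdal \cite{GM} found that $\log\PP(u_x>a)$ should be
of order $-a^{3}$. Balkovsky, Falkovich, Kolokolov and Lebedev \cite{BFKL} then
argued, by a formal saddle point (``instanton'') evaluation of a path integral,
that
\begin{equation}
\log \PP(u_x<-a)\sim -\mathrm{const}\cdot(\nu a)^{3/2}\quad\text{as }
a\uparrow\infty .  \label{BFKL}
\end{equation}
The exponent $3/2$ has been debated. It agrees with numerical solutions of the
instanton equations \cite{ChS}, while direct simulation \cite{Go} gave a value
near $1.15$; in \cite{GGSV} the discrepancy is attributed, on numerical
grounds, to slow convergence. To our knowledge, neither prediction has been
proved for (\ref{SBE}).

\bigskip

We prove both, in the following form. As $a\uparrow\infty$,
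\begin{align}
\log \PP(u_x>a)&=-\frac{a^{3}}{3B}-\frac{\nu D}{10B^{2}}\,a^{2}+o(a^{2}),
\label{right}\\
\log \PP(u_x<-a)&=-\kappa\,(8\nu a)^{3/2}+o(a^{3/2}).  \label{left}
\end{align}
Here $\kappa\in(0,\infty)$ depends on $\chi$ only. It is the least energy with
which a control can produce a shock of unit height in the inviscid equation. We
show that $\kappa\geq 1/(18\pi\chi(0))$, with equality when the first Fourier
mode of the force dominates. In that case the left tail sees the force only
through the rate of energy input, $\chi(0)/2$. We have not met this value of
$\kappa$, or the second term in (\ref{right}), even as predictions.

The approach is taken from Deuschel, Friz, Jacquier and Violante \cite{DFJV},
who used it for stochastic volatility models. They observe that a scaling
relation converts a tail problem into a small noise problem. The leading
constant $c_1$ is then the value of a control problem, whose candidate
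minimizers solve Hamiltonian ODEs. Parameters which vanish under the scaling
reappear in a second exponential constant $c_2$, found by linearizing along the
minimizer. In our case the vanishing parameter is the viscosity. The theorem
used in \cite{DFJV} concerns finite-dimensional diffusions on a finite time
interval, and cannot be applied here: our state space is infinite-dimensional,
the horizon is infinite, viscosity is a singular perturbation, and the limiting
equation has shocks. We work with maximum principles instead. In place of their
non-focality condition, we have to check that the optimal characteristics are
not absorbed by a shock before the final time.

Let us compare with earlier mathematical work. The stationary state was
constructed by Sinai \cite{Si} and, for $\nu=0$, by E, Khanin, Mazel and Sinai
\cite{EKMS00}. Boritchev \cite{Bo}, see also \cite{BK}, obtained the sharp
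order in $\nu$ of each fixed moment of $u_x$; such bounds do not determine the
tails. The closest results we know are those of Ryan and Avellaneda \cite{RA},
who analyse the tails of $u$ and its derivatives for the \textit{unforced}
viscous equation with Gaussian initial data, where the Hopf--Cole formula gives
the solution explicitly. The papers \cite{EKMS97,EV} study the forced equation
in the inviscid limit. They also find a cubic right tail, but the left tail
found there is algebraic, since $\nu\downarrow0$ is taken before
$a\uparrow\infty$.

We note that (\ref{right}) and (\ref{left}) are statements about logarithms of
probabilities. Unlike \cite{DFJV}, we do not obtain algebraic prefactors or
pointwise expansions of densities.

\section{The main result}

We assume throughout that
\[
\chi(x)=\sum_{k\geq1}\chi_k\cos kx\in C^{\infty}(\T),\qquad \chi_k\geq0,\qquad
\gcd\{k:\chi_k>0\}=1 .
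\]
The last condition says that $2\pi$ is the least period of the force, which can
be arranged by rescaling space. Put
$\sigma(x)=(\sqrt{\chi_k}\cos kx,\sqrt{\chi_k}\sin kx)_{k\ge1}\in\ell^2$ and
$\eta(t,x)=\langle\sigma(x),W_t\rangle$, with $W$ a two-sided cylindrical
Brownian motion. Then $\langle\sigma(x),\sigma(y)\rangle=\chi(x-y)$ and
$|\sigma'|^2=2B$. We use the following known fact \cite{Si,Bo,BK}. Equation
(\ref{SBE}) has a unique stationary law, and the stationary solution is
continuous in time with values in every $C^n(\T)$, with $u(t)$ independent of
the increments of $W$ after time $t$. By uniqueness, the stationary law is
invariant under translations in $x$.

A \textit{control} is a square integrable function $h(t)$ with values in
$\ell^2$. Its energy and its force are
\[
I(h)=\frac12\int|h(t)|^2dt,\qquad f(t,x)=\langle\sigma(x),h(t)\rangle ,
\]
and $I_{[s,t]}(h)$ is the energy spent during $[s,t]$. Let $F$ be the primitive
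of $f$ in $x$ with mean zero. An \textit{inviscid solution} on a time interval
is a continuous function $H(t,x)$, periodic in $x$, such that for all $s<t$ in
that interval
\begin{equation}
H(t,x)=\min_{\xi(t)=x}\Big\{H(s,\xi(s))+\int_s^t\Big(\tfrac12\dot\xi^2
+F(\tau,\xi)\Big)d\tau\Big\}.  \label{LO}
\end{equation}
This is the Lax--Oleinik formula: $H_x$ is the entropy solution of
$v_t+vv_x=f$. After the initial time $H(t,\cdot)$ is semiconcave, and has
one-sided derivatives $H_x(t,x-)\geq H_x(t,x+)$. For $0<r\leq2\pi$ define
\[
\kappa(r)=\inf\big\{I(h):\ h\text{ has an inviscid solution on }(-\infty,0]
\text{ with }H_x(0,r-)-H_x(0,0+)\geq1\big\},
\]
and let $\kappa=\kappa(2\pi)$. For $r=2\pi$ the constraint asks for a shock of
height at least one.

\begin{theorem}
\label{main}\textbf{(Small noise)} Fix $\nu>0$, let $\delta=\nu\eps^{2/3}$, and
let $v$ be the stationary mean-zero solution of
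\begin{equation}
dv=(\delta v_{xx}-vv_x)\,dt+\eps\,d\eta .  \label{SNP}
\end{equation}
Then, as $\eps\downarrow0$,\newline
(i) $\eps^2\log\PP\big(v_x(0,0)>1\big)=-c_1-c_2\delta+o(\delta)$, where
$c_1=1/(3B)$ and $c_2=D/(10B^2)$;\newline
(ii) $\eps^2\log\PP\big(\delta v_x(0,0)<-1/8\big)\to-\kappa$.
\end{theorem}

\begin{proposition}
\label{kappa}\textbf{(Cost of a shock)} We have $\kappa<\infty$ and, for
$0<r\leq2\pi$,
\begin{equation}
\kappa(r)\geq\Big(9\int_0^r(\chi(0)-\chi(x))\,dx\Big)^{-1};\qquad
\text{in particular }\kappa\geq\frac1{18\pi\chi(0)} .  \label{kbound}
\end{equation}
Equality holds for all $r$ under the large-scale condition
\begin{equation}
\chi_1\geq\frac23\sum_{k\geq2}k^2(k^2-1)\chi_k .  \tag{LS}\label{LS}
\end{equation}
\end{proposition}

\begin{remark}[Role of the large-scale condition]
Condition (\ref{LS}) covers single-mode forcing and its small perturbations;
for two modes it reads $\chi_1\geq8\chi_2$. It is not needed in theorem
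\ref{main}. Without it, we only have the variational description of $\kappa$
and the bound (\ref{kbound}).
\end{remark}

The proofs are in section \ref{appl}, after some preparation in section
\ref{comp}.

\section{Tail asymptotics}

\begin{corollary}
\label{tail}\textbf{(Gradients)} The expansions (\ref{right}) and (\ref{left})
hold for every $\nu>0$. Under (\ref{LS}),
\[
\log\PP(u_x<-a)\sim-\frac{8\sqrt2}{9\pi}\,\frac{(\nu a)^{3/2}}{\chi(0)}
\quad\text{as }a\uparrow\infty .
\]
\end{corollary}

\begin{proof}
By Brownian scaling, for $U>0$,
\begin{equation}
v(t,x)=U^{-1}u(t/U,x)  \label{scaling}
\end{equation}
is a stationary solution of (\ref{SNP}) with $\eps=U^{-3/2}$ and
$\delta=\nu/U$. With $U=a$, theorem \ref{main}(i) becomes (\ref{right}). With
$U=\sqrt{8\nu a}$ we have $\delta v_x=u_x/(8a)$, and theorem \ref{main}(ii)
becomes (\ref{left}). The last claim follows from proposition \ref{kappa}.
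\end{proof}

The same scaling applies to velocity increments. By periodicity, a negative
increment over a distance $r$ is a positive one over the distance $2\pi-r$, so
the next statement covers both signs. Its proof is in section \ref{comments}.

\begin{corollary}
\label{incr}\textbf{(Increments)} For $0<r<2\pi$,
\[
\limsup_{U\to\infty}U^{-3}\log\PP\big(u(0,r)-u(0,0)>U\big)\leq
-\Big(9\int_0^r(\chi(0)-\chi(x))\,dx\Big)^{-1}.
\]
Under (\ref{LS}) the limit exists and equals the right-hand side.
\end{corollary}

\section{Computational aspects\label{comp}}

We collect the steps which reduce theorem \ref{main} to deterministic
computations. The letters $K,c$ denote positive constants, independent of
$\eps$, which may change from line to line. Note that $\eps\asymp\delta^{3/2}$,
and that $\|v(0)\|_\infty/\delta$ has a fixed law by (\ref{scaling}).

\begin{itemize}
\item \textbf{Splitting the noise.} We say that the noise \textit{splits as}
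$(h,\gamma)$ on $[s_0,s_1]$ if
\[
\eps\eta(t)-\eps\eta(s_0)=\int_{s_0}^tf(\tau)\,d\tau+\zeta(t),\qquad
\|\zeta\|:=\max_{j\leq3}\sup_{t,x}|\partial_x^j\zeta|\leq\gamma .
\]
Then $w=v-\zeta$ solves $w_t+vv_x=\delta v_{xx}+f$. It has a periodic primitive
$G$, unique up to a constant, with
\begin{equation}
G_t+\tfrac12(G_x+\zeta)^2=\delta(G_{xx}+\zeta_x)+F .  \label{HJ}
\end{equation}
The function $z=w_x=G_{xx}$ satisfies
\begin{equation}
z_t+vz_x-\delta z_{xx}=-v_x^2+f_x-v\zeta_{xx}+\delta\zeta_{xxx},\qquad
|f_x|\leq b(t):=\sqrt{2B}\,|h(t)| .  \label{zeq}
\end{equation}

\item \textbf{Gaussian estimates.} Let $L=s_1-s_0$, and let $K_0$ be the median
of $\|\eta\|$ over $[0,1]$. Borell's inequality \cite{Bog} gives, for every
$E>0$,
\begin{equation}
\PP\big(\text{no splitting }(h,K_0\eps\sqrt L)\text{ has }I(h)\leq E\big)
\leq e^{-E/\eps^2}.  \label{G1}
\end{equation}
The Cameron--Martin formula and the symmetry of balls give, for given $h$,
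\begin{equation}
\PP\big(\text{the noise splits as }(h,\gamma)\big)\geq e^{-I(h)/\eps^2}\,
\PP(\eps\|\eta\|\leq\gamma),  \label{G2}
\end{equation}
where the norm is taken over $[0,L]$. Finally,
\begin{equation}
\PP(\eps\|\eta\|\leq\gamma)\geq\exp(-KL\eps^2/\gamma^2).  \label{G3}
\end{equation}
Indeed, a Brownian motion stays in $[-r,r]$ up to time $L$ with probability at
least $e^{-\pi^2L/(8r^2)}$. Apply this to both components of the $k$-th mode,
with $r=\gamma/(4\eps k^5\sqrt{\chi_k})$, and use $\sum k^{10}\chi_k<\infty$.

\item \textbf{Characteristics.} The Hamiltonian of (\ref{LO}) is
$\frac12p^2-F(t,x)$, and minimizers solve the Hamiltonian ODE
$\ddot\xi=f(t,\xi)$. Let $H$ be an inviscid solution on $(-\infty,0]$. A
\textit{characteristic} is a curve on $(-\infty,0]$ which attains the minimum
in (\ref{LO}) for all $s<t$. We recall some standard facts
\cite{CS,EKMS00}. Every $x$ is the end point of a characteristic, obtained by
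concatenating minimizers, and its final velocity lies in
$[H_x(0,x+),H_x(0,x-)]$. Both extreme values occur, as one sees by approaching
$x$ through points of differentiability. Two characteristics that are distinct
on $\T$ cannot meet at a negative time, since their concatenation would be a
minimizer with a corner. The problem is invariant under translations, and under
\begin{equation}
H\mapsto\lambda H(\lambda t,x),\qquad h\mapsto\lambda^2h(\lambda t),
\label{homog}
\end{equation}
which multiplies velocities by $\lambda$ and the energy by $\lambda^3$.

\item \textbf{Vanishing viscosity.} Let $G_n$ solve (\ref{HJ}) on $[s_0,s_1]$
with $\delta_n,\gamma_n\to0$, $h_n\to h$ weakly in $L^2$, and
$G_n(s_0,\cdot)\to g$ uniformly. Then $G_n$ converges uniformly to the inviscid
solution with control $h$ and initial value $g$. To see this, note that
$\Xi_n=\int_{s_0}^tF_n$ converges to $\Xi=\int_{s_0}^tF$ in
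$C([s_0,s_1];C^2)$. Hence $G_n-\Xi_n$ solves a viscous Hamilton--Jacobi
equation whose Hamiltonian converges locally uniformly to
$\frac12(p+\Xi_x)^2$. The latter is continuous, with $x$-derivative
$O(1+|p|)$, so the comparison and stability theorems for viscosity solutions
apply \cite{CIL,FS}. The limit is the value function for the Lagrangian
$\frac12\dot\xi^2-\Xi_x\dot\xi$, and an integration by parts gives (\ref{LO}).

We shall combine this with an elementary fact. If $g_n\to g$ uniformly,
$g_n''\leq K$ and $x_n\to x$, then
\begin{equation}
\text{all limit points of }g_n'(x_n)\text{ lie in }[g'(x+),g'(x-)].
\label{super}
\end{equation}
(Pass to the limit in $g_n(x_n+y)\leq g_n(x_n)+g_n'(x_n)y+Ky^2/2$.)

\item \textbf{The viscous scale.} Fix $(t_0,x_0)$ and write, for $t\leq0$,
\[
v(t_0+\delta t,x_0+\delta x)=\hat v(t,x)+Z(t,x),
\]
where $Z$ is the function $\zeta+\int_{t_0}^{\cdot}f$ evaluated at the same
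point. If $I(h)\leq K$, then $Z,Z_x,Z_{xx}$ are $O(\gamma+\sqrt{\delta|t|})$,
and
\begin{equation}
\hat v_t+(\hat v+Z)\hat v_x-\hat v_{xx}=Z_{xx}-(\hat v+Z)Z_x .  \label{inner}
\end{equation}
Suppose that $|v|\leq K$ on $[t_0-1,t_0]\times\T$ and $\gamma\le 1$. Then
(\ref{inner}) is a linear parabolic equation with bounded drift, source and
solution. By the interior $W^{2,1}_p$ estimates \cite[Ch.~VII]{Li}, $\hat v$
and $\hat v_x$ are bounded in a H\"older norm on each compact subset of
$(-\infty,0]\times\R$, uniformly for small $\delta$. In particular,
\begin{equation}
\delta\,|v_x(t_0,\cdot)|\leq K .  \label{gradbound}
\end{equation}
\end{itemize}

The next lemma is the Oleinik--Kruzhkov estimate, whose use for (\ref{SBE}) we
take from \cite{Bo,BK}. We need it with the sharp constant. It holds for
arbitrary initial data, which is how we handle stationarity.

\begin{lemma}[Riccati inequality]
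\label{riccati}Suppose the noise splits as $(h,\gamma)$. Set
\[
M(t)=\max_xz(t,x),\qquad\theta=20(\gamma+\sqrt{\gamma\delta}),\qquad
N=(M-\theta)_+ .
\]
Then $|w|\leq2\pi M$, and $N'\leq-N^2+b$ almost everywhere. If $s<t$,
$\lambda>0$ and $3BI_{[s,t]}(h)\leq\lambda^3$, then
\begin{equation}
M(t)\leq\theta+\lambda+8\lambda^{-2}(t-s)^{-3}.  \label{oleinik}
\end{equation}
For an inviscid solution, $H_{xx}(t,\cdot)$ obeys the same upper bound with
$\theta=0$.
\end{lemma}

\begin{proof}
The first claim holds because $w$ has mean zero. The function $M$ is absolutely
continuous, and for almost every $t$ its derivative equals $z_t$ at a maximum
point. By (\ref{zeq}),
\[
M'\leq-M^2+9\gamma M+\gamma(\gamma+\delta)+b .
\]
For $M>\theta$ this is at most $-M^2+\theta M+b\leq-N^2+b$, while $N'=0$ almost
everywhere on $\{N=0\}$.

Let $J$ be Lipschitz with $J(s)=0$ and $J(t)=1$. Then
$(NJ^2)'\leq J'^2+bJ^2$, so that
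\[
N(t)\leq\int_s^t(J'^2+bJ^2)\,d\tau .
\]
Take $J(\tau)=(1+\lambda(t-\tau))^{-1}$ on the second half of $[s,t]$, and take
$J$ linear on the first half. The linear piece lies below the tangent to the
convex function $(1+\lambda(t-\tau))^{-1}$ at the midpoint. Therefore
\[
\int J^4\leq\frac1{3\lambda},\qquad
\int J'^2\leq\frac\lambda3+\frac8{\lambda^2(t-s)^3}.
\]
Since $\int b^2\leq4\lambda^3/3$, Cauchy--Schwarz gives
$\int bJ^2\leq2\lambda/3$, and (\ref{oleinik}) follows. For an inviscid
solution, perturb a minimizer in (\ref{LO}) by $\pm yJ$. As $F_{xx}\leq b$, we
get $H(t,x+y)+H(t,x-y)-2H(t,x)\leq y^2\int(J'^2+bJ^2)$.
\end{proof}

From now on
\begin{equation}
T=\delta^{-2/5},\qquad\gamma_*=K_0\eps\sqrt T\asymp\delta^{13/10}.
\label{param}
\end{equation}
With $\gamma=\gamma_*$, each of $\gamma$, $\theta$ and $T^{-3}$ is $o(\delta)$.

\begin{lemma}[Passage to the inviscid problem]
\label{passage}(a) Suppose that, along a sequence $\eps\to0$ and for some
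realizations, the noise splits as $(h,\gamma_*)$ on $[-T,0]$ with $I(h)\leq E$.
Then $G_{xx}\leq K$ and $|v|\leq K$ for $t\geq-T+1$. Along a subsequence, and
after adding constants, $G$ converges locally uniformly to an inviscid solution
on $(-\infty,0]$ whose control has energy at most $E$.\newline
(b) Let $H$ be an inviscid solution on $(-\infty,s]$, $s\geq0$, with control
$h$, and let $\beta>0$. For small $\eps$ there is an event of probability at
least $\frac14e^{-I(h)/\eps^2}$ on which the noise splits as $(h,O(\eps))$ on
an interval containing $[-1,s]$, and
\[
|G-H-\mathrm{const}|\leq\beta,\qquad G_{xx}\leq K,\qquad|v|\leq K
\qquad\text{on }[-1,s]\times\T .
\]
Here $K$ does not depend on $\beta$.
\end{lemma}

\begin{proof}
The bounds on $G_{xx}$ and $v$ follow from lemma \ref{riccati} in both cases.

(a) Normalize $G(0,\cdot)$ to have mean zero. By (\ref{HJ}) the mean of $G$
changes at a bounded rate. Hence we can choose a subsequence along which
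$G(-j,\cdot)$ converges uniformly for every $j\in\mathbb N$, and $h$, extended
by zero, converges weakly. Apply the vanishing viscosity limit on each $[-j,0]$.

(b) Letting the initial time tend to $-\infty$ in lemma \ref{riccati} gives
$H_{xx}(t,\cdot)\leq(3BI_{(-\infty,t]}(h))^{1/3}$. Thus we can fix $T_0\geq2$
such that the oscillation of $H(-T_0,\cdot)$ is at most $\beta/2$. The inviscid
solution $\tilde H$ started from zero at time $-T_0$ then differs from $H$ by a
constant and an error of at most $\beta/2$. Consider the event that
$\|v(-T_0)\|_\infty\leq\sqrt\delta$ and that the noise splits as
$(h,K_0\eps\sqrt{T_0+s})$ on $[-T_0,s]$. By independence and (\ref{G2}) it has
the required probability. By the vanishing viscosity limit,
$G-G(-T_0,0)\to\tilde H$ uniformly over this event.
\end{proof}

\section{Application to the velocity gradient\label{appl}}

\subsection{The right tail}

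In this section we prove theorem \ref{main}(i). Let
\[
m(t)=\frac1{1-t},\qquad\text{so that }m'=m^2 .
\]
This is the gradient along the instanton of \cite{GM}.

\subsubsection{Finding the minimizer and computing $c_1$}

Suppose that, along a sequence $\eps\to0$ and for some realizations,
\begin{equation}
\text{the noise splits as }(h,\gamma_*)\text{ on }[-T,0],\qquad
I(h)\leq c_1+O(\delta),\qquad v_x(0,0)\geq1 .  \label{seq}
\end{equation}
We freeze these realizations and fix $S>0$. By lemma \ref{riccati}, $M$ and
$|v|$ are bounded on $[-S,0]$.

The maximum principle discards the viscous term in (\ref{zeq}). To retain its
effect, we average $z$ over a backward diffusion, as in the adjoint method of
Evans \cite{Ev}. With an auxiliary Brownian motion $\tilde W$, whose
expectation we denote by $\mathsf E$, let
\[
dX_s=-v(-s,X_s)\,ds+\sqrt{2\delta}\,d\tilde W_s,\qquad X_0=0,
\]
and let $X'$ be an independent copy of $X$. For $t\in[-S,0]$ put
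\[
y(t)=\big(\mathsf E\,z(t,X_{-t})\big)_+\leq M(t),\qquad
\Theta(t)=\mathsf E\,\omega(X_{-t}-X'_{-t}),\qquad
\omega=\chi''-\chi''(0)\geq0 .
\]
Observe that
$|\mathsf E\sigma'(X_{-t})|^2=-\mathsf E\chi''(X_{-t}-X'_{-t})=2B-\Theta(t)$.
It\^o's formula, (\ref{zeq}) and Jensen's inequality therefore give, almost
everywhere,
\begin{equation}
y'\leq-y^2+|h|\sqrt{2B-\Theta}+K\gamma_* .  \label{yeq}
\end{equation}

\begin{lemma}
\label{instanton}Under (\ref{seq}), both $M$ and $y$ converge to $m$ uniformly
on $[-S,0]$. Moreover, $y(-S)^3\leq3BI_{[-T,-S]}(h)+o(\delta)$.
\end{lemma}

\begin{proof}
Let $Y$ be either $N$ or $y$. Then $Y$ is bounded, $Y(0)\geq1-o(1)$, and
$Y'=-Y^2+b-e+K\gamma_*$ for some function $e\geq0$. Since
$\frac12|h|^2=b^2/(4B)$,
\begin{equation}
\frac12|h|^2-\frac{(Y^3)'}{3B}=\frac{(b-2Y^2)^2}{4B}+\frac{Y^2e}{B}
+O(\gamma_*).  \label{square}
\end{equation}
Put $\lambda^3=3BI_{[-T,-S]}(h)$. Applying (\ref{oleinik}) with
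$\max(\lambda,1/T)$ in place of $\lambda$ shows that $Y(-S)\leq\lambda+o(1)$.
The integral of (\ref{square}) over $[-S,0]$ is thus at most
$I(h)-Y(0)^3/(3B)+o(1)$.

As $c_1=1/(3B)$, it follows that $Y(0)\to1$, that $b-2Y^2\to0$ in $L^2$, and
that $Y^2e\to0$ in $L^1$. Consequently $(Y^3)'-3Y^4\to0$ in $L^1$, and
Gronwall's lemma, applied to $Y^3$, gives $Y\to m$ uniformly. In particular
$\lambda$ is bounded away from zero. A second use of (\ref{oleinik}) now gives
$y(-S)\leq\lambda+\theta+O(T^{-3})=\lambda+o(\delta)$.
\end{proof}

\subsubsection{Computing $c_2$: the upper bound}

Viscosity spreads out the backward particle, and the control cannot act
optimally at all of its positions. The next lemma measures this loss.

\begin{lemma}
\label{spread}Under (\ref{seq}), for every $t\in[-S,0]$,
\[
\liminf\,\Theta(t)/\delta\geq\frac{2D}3\Big(\frac1{m(t)}-m(t)^2\Big).
\]
\end{lemma}

\begin{proof}
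Fix $\Lambda>0$. Let $q(r)=2(1-\cos r)$ and
$g=\Lambda\delta\,(1-e^{-q/(\Lambda\delta)})$. We have
\[
qe^{-q/(\Lambda\delta)}\leq g\leq\min(q,\Lambda\delta),\qquad q''=2-q,\qquad
q'^2\leq4q,
\]
and $0\leq rq'(r)\leq2q(r)$ for $|r|\leq\pi$. Hence, for $|r|\leq\pi$,
\[
0\leq rg'\leq2g,\qquad g''\geq2-\Big(1+\frac6{\Lambda\delta}\Big)g .
\]
The process $X-X'$ has quadratic variation $4\delta\,ds$. If $r\in[-\pi,\pi]$
represents $X-X'$ modulo $2\pi$, then
$r\,(v(X)-v(X'))\leq(M+\gamma_*)r^2$. So $j(s)=\mathsf Eg(X_s-X_s')$ satisfies
\[
j'(s)\geq4\delta-\big(2M(-s)+2\gamma_*+2\delta+12/\Lambda\big)j(s),\qquad
j(0)=0 .
\]
Now $\omega(r)=\sum k^2\chi_k(1-\cos kr)$ is asymptotic to $Dr^2/2$ at zero,
and is positive elsewhere on $\T$. Therefore $\omega\geq(D/2-o(1))g$. Use
$M\to m$, and then let $\Lambda\to\infty$. We obtain
\[
\liminf\frac{\Theta(t)}\delta\geq2D\int_t^0\frac{m(t)^2}{m(\tau)^2}\,d\tau
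=\frac{2D}3\Big(\frac1{m(t)}-m(t)^2\Big),
\]
as claimed.
\end{proof}

Multiply (\ref{yeq}) by $y^2/B$ and apply Young's inequality. This gives
\[
\frac{(y^3)'}{3B}\leq\frac12|h|^2-\frac{y^4\Theta}{2B^2}+K\gamma_* .
\]
We integrate over $[-S,0]$, and use $y(0)\geq1-\gamma_*$ together with the last
claim of lemma \ref{instanton}:
\[
I(h)\geq\frac1{3B}+\frac1{2B^2}\int_{-S}^0y^4\Theta\,dt-o(\delta).
\]
By lemmas \ref{instanton} and \ref{spread} and Fatou's lemma, and since $S$ is
arbitrary,
\[
\liminf\frac{I(h)-c_1}\delta\geq\frac D{3B^2}\int_{-\infty}^0(m^3-m^6)\,dt
=\frac D{3B^2}\Big(\frac12-\frac15\Big)=c_2 .
\]
Thus, if $c'<c_2$ and $\eps$ is small, the event $v_x(0,0)\geq1$ is
incompatible with a splitting $(h,\gamma_*)$ of energy at most
$c_1+c'\delta$. By (\ref{G1}), this proves the upper bound in theorem
\ref{main}(i).

\subsubsection{Computing $c_2$: the lower bound}

Since $\delta/\eps^2\asymp\delta^{-2}$, we may lose factors
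$\exp(-o(\delta^{-2}))$ in probability. We use this freedom to make the initial
state and the residual noise very small.

\paragraph{Preparing the initial state}

Let $\gamma_0=\delta^{19/10}$ and $L=4\delta^{-1}\log(1/\delta)$. Suppose that
$\|v(-T-L)\|_{L^2}\leq1$, and that the noise splits as $(0,\gamma_0)$ on
$[-T-L,-T]$. We have
$\int wvv_x=\int(\frac12w^2\zeta_x+w\zeta\zeta_x)$. The Poincar\'e inequality
and $\gamma_0=o(\delta)$ then give
\[
\frac d{dt}\|w\|_{L^2}^2\leq-\delta\|w\|_{L^2}^2+K\delta\gamma_0^2 .
\]
By independence and (\ref{G3}), it follows that
\begin{equation}
\PP\big(\|v(-T)\|_{L^2}\leq K\gamma_0\big)\geq
\exp\big(-K\delta^{-9/5}\log(1/\delta)\big).  \label{prep}
\end{equation}

\paragraph{Choosing the control}

Fix $\beta>0$ and work on $[-T,t_1]$, where $t_1=\beta\delta$. Put
$\alpha=D/(10B)$ and $V=(\chi(0)-\chi)/B$. On $[-\pi,\pi]$ we have
$V\asymp x^2$ and $V=x^2-\frac{5\alpha}{12}x^4+O(x^6)$. Hence
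\begin{equation}
V'^2=4V-5\alpha V^2+O(V^3),\qquad V''=2-5\alpha V+O(V^2).  \label{Vexp}
\end{equation}
The control $h=P(t)\sigma'(0)/B$ has force $PV'$ and energy $B^{-1}\int P^2$.
After adding a function of time to $G$, we may take $F=PV$ in (\ref{HJ}).

We look for an approximate solution $\Phi_0=A_0+A_1V+A_2V^2$ whose coefficients
vanish at time $-T$. With $m_0=m(-T)$, define
\begin{gather*}
A_1=\tfrac12\big(m-m_0^3m^{-2}\big),\qquad A_0'=2\delta A_1,\qquad
A_2'=-8A_1A_2+\tfrac52\alpha A_1^2,\\
P_0=A_1'+2A_1^2=m^2+\tfrac12m_0^6m^{-4},\qquad
P=P_0+\delta(5\alpha A_1-12A_2).
\end{gather*}
Then $0\leq A_1,A_2\leq Km$, $\frac12m^2\leq A_1'\leq\frac32m^2$ and
$|A_2'|\leq Km^2$. For fixed $t$, variation of constants and dominated
convergence show that $A_1\to m/2$ and $A_2\to\alpha m/8$. Thus
$5\alpha A_1-12A_2\to\alpha m$. Since $m_0^3=o(\delta)$, dominated convergence
gives
\begin{equation}
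I(h)=\frac1B\Big(\frac{m(t_1)^3}3+2\alpha\delta\int_{-\infty}^0m^3dt\Big)
+o(\delta)=c_1+\Big(c_2+\frac\beta B\Big)\delta+o(\delta).  \label{cost}
\end{equation}

\paragraph{Barriers}

Write $\mathcal E[\Phi]=\Phi_t-A_0'+\frac12\Phi_x^2-P_0V$. By (\ref{Vexp}) and
the choice of coefficients,
\begin{equation}
\mathcal E[\Phi_0]=O(m^2V^3),\qquad
\delta\,\partial_x^2\Phi_0=A_0'+(P_0-P)V+O(\delta mV^2).  \label{resid}
\end{equation}
For constants $\Lambda$ (large) and $\mu$ (small) set
\[
\Phi_+=\Phi_0+\Lambda mV^3,\qquad
\Phi_-=A_0+\int_0^V(A_1+2A_2s)e^{-\Lambda s^2}ds-\mu mV^3 .
\]
We claim that $\pm\mathcal E[\Phi_\pm]\geq cm^2V^3$. For $\Phi_+$ this holds
because $A_1,A_2\geq0$ implies
$\mathcal E[\Phi_+]\geq\mathcal E[\Phi_0]+\Lambda m^2V^3$.

For $\Phi_-$, first take $\mu=0$, so that
$|\partial_x\Phi_-|\leq|\partial_x\Phi_0|$. If $V_0$ is small, then
$A_1'+2A_2's\geq m^2/4$ for $s\leq V_0$. For $V\leq V_0$ we get
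\[
\mathcal E[\Phi_-]\leq\mathcal E[\Phi_0]-\frac{m^2}4\int_0^V
(1-e^{-\Lambda s^2})ds\leq m^2\big(KV^3-c\min(\Lambda V^3,V)\big),
\]
with $K,c$ independent of $\Lambda$ and $V_0$. This is at most $-m^2V^3$ when
$V_0$ is small and $\Lambda$ is large. On $\{V\geq V_0\}$ the terms
$\partial_t\Phi_--A_0'$ and $(\partial_x\Phi_-)^2$ are $o(m^2)$ uniformly as
$\Lambda\to\infty$, while $P_0V\geq m^2V_0$. This proves the claim for $\mu=0$.
A small $\mu>0$ changes $\mathcal E$ only by $O(\mu m^2V^3)$, so the claim
persists.

\paragraph{Comparison}

Consider the event $\Omega$ on which $\|v(-T)\|_{L^2}\leq K\gamma_0$ and the
noise splits as $(h,\gamma)$ on $[-T,t_1]$, where $\gamma=\delta^{21/10}$. As
$T\eps^2/\gamma^2\asymp\delta^{-8/5}$, estimates (\ref{G2}), (\ref{G3}) and
(\ref{prep}) give
\begin{equation}
\eps^2\log\PP(\Omega)\geq-I(h)-o(\delta).  \label{Omega}
\end{equation}
We have $\partial_x^2(\Phi_\pm-\Phi_0)=O(mV^2)$ and
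$|\partial_x\Phi_\pm|\leq KmV^{1/2}$. By (\ref{resid}) and Young's inequality,
\begin{align*}
\pm\Big(\partial_t\Phi_\pm+\tfrac12(\partial_x\Phi_\pm+\zeta)^2
&-\delta(\partial_x^2\Phi_\pm+\zeta_x)-PV\Big)\\
&\geq cm^2V^3-K\big(\delta mV^2+\gamma mV^{1/2}+\gamma\delta\big)\\
&\geq-K\big(\delta^3/m+\gamma^{6/5}+\gamma\delta\big)\geq-K\delta^{5/2}.
\end{align*}
Over $[-T,t_1]$ this error adds up to $O(\delta^{21/10})$. Normalize
$G(-T,0)=0$. By Young's inequality again,
\[
|G(-T,x)|\leq K\gamma_0|x|^{1/2}\leq\mu m_0V^3+K\gamma_0^{12/11}m_0^{-1/11}
\leq\pm\Phi_\pm(-T,x)+K\delta^{2+1/30}.
\]
The parabolic comparison principle now shows that
$\Phi_--K\delta^{2+1/30}\leq G\leq\Phi_++K\delta^{2+1/30}$. In particular,
\[
G(t_1,x)=A_0(t_1)+A_1(t_1)x^2+O\big(x^4+\delta^{2+1/30}\big).
\]
Choose $r>0$ with $r^4=\delta^{2+1/30}$. Then $r^2=o(\delta)$ and
\[
\frac{G(t_1,r)+G(t_1,-r)-2G(t_1,0)}{r^2}=2A_1(t_1)+o(\delta)
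=1+\beta\delta+o(\delta).
\]
Up to $O(\gamma)$, the left side is the average of $v_x(t_1,\cdot)$ against the
probability density $(r-|x|)_+/r^2\leq1/r$. Moreover $v_x(t_1,\cdot)\leq K$ by
lemma \ref{riccati}. On $\Omega$, the set $\{x:v_x(t_1,x)>1\}$ therefore has
measure at least $c\delta r\geq\delta^2$. By invariance in $t$ and $x$,
\[
\PP\big(v_x(0,0)>1\big)\geq\frac{\delta^2}{2\pi}\,\PP(\Omega).
\]
We insert (\ref{cost}) and (\ref{Omega}) and let $\beta\downarrow0$. This
completes the proof of theorem \ref{main}(i).

\subsection{The left tail}

A viscous travelling front of height $j$ has least slope $-j^2/(8\delta)$. This
is the mechanism behind (\ref{BFKL}), as proposed in \cite{BFKL}. To prove
theorem \ref{main}(ii), we show that a steep slope requires a shock of the
corresponding height, and that such a shock produces the slope.

\subsubsection{From steep gradients to shocks}

Suppose that, in the setting of lemma \ref{passage}(a), we also have
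$\delta v_x(0,0)\leq-1/8$. Let $H$ be the limit given there, and put
$v_\pm=H_x(0,0\pm)$. We claim that $v_--v_+\geq1$.

Pass to the viscous scale at $(t_0,x_0)=(0,0)$. Along a further subsequence,
$\hat v$ and $\hat v_x$ converge locally uniformly. By (\ref{inner}), and by
(\ref{super}) applied to $G(\delta t,\cdot)$, the limit $\bar v$ satisfies
\[
\bar v_t+\bar v\bar v_x=\bar v_{xx},\qquad v_+\leq\bar v\leq v_-
\quad\text{on }(-\infty,0]\times\R,\qquad\bar v_x(0,0)\leq-\tfrac18 .
\]
The Hopf--Cole formula, started at time $-R$, gives
\[
\bar v_x(0,0)=\frac1R-\frac12\mathrm{Var}(p),
\]
where the random variable $p$ has density proportional to
$\exp\big(-\frac R2\int_0^p(s-\bar v(-R,-Rs))\,ds\big)$. Let $d(p)$ be $p$
minus its nearest point in $[v_+,v_-]$. An integration by parts shows that
\[
\frac R2\,\mathsf E\,d(p)^2\leq\frac R2\,\mathsf E\big[d(p)\,
(p-\bar v(-R,-Rp))\big]=\mathsf E\,d'(p)\leq1 .
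\]
Hence $\mathrm{Var}(p)\leq\big((v_--v_+)/2+\sqrt{2/R}\big)^2$. Letting
$R\to\infty$, we find $1/8\leq(v_--v_+)^2/8$, which is the claim.

The claim implies $E\geq\kappa$. Thus, for $E<\kappa$ and small $\eps$, the
event $\delta v_x(0,0)\leq-1/8$ is incompatible with a splitting
$(h,\gamma_*)$ of energy at most $E$. By (\ref{G1}), this proves the upper
bound in theorem \ref{main}(ii).

\subsubsection{From shocks to steep gradients}

Let $E>\kappa$. By (\ref{homog}), there is an inviscid solution $H$ with
$I(h)<E$ and $v_--v_+>1$, where again $v_\pm=H_x(0,0\pm)$. Continue it to
positive times with $h=0$. By (\ref{LO}), as $s\downarrow0$,
\begin{equation}
\frac{H(st,sx)-H(0,0)}s\to H_*(t,x):=\min_\pm\Big(v_\pm x-\tfrac12v_\pm^2t\Big)
\label{riemann}
\end{equation}
locally uniformly on $[0,\infty)\times\R$. Put $p_0=(v_-+v_+)/2$. For
$v_+<p<v_-$, the function $H_*(t,x)-px$ is maximal only at $x=p_0t$, and
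\[
\max_x\,(H_*(t,x)-px)=-\tfrac12p^2t-\tfrac12(v_--p)(p-v_+)\,t .
\]
Choose $\beta>0$ and a compact interval $\Pi$ around $p_0$ on which
$\frac12(v_--p)(p-v_+)\geq\frac18+3\beta$. Define
\[
\Gamma_p(t)=\max\big\{G(t,x)-px:\ |x|\leq(|p_0|+1)s\big\},\qquad
0\leq t\leq s,\quad p\in\Pi .
\]
Fix a small $s$, using (\ref{riemann}). Then let $\Omega$ be the event of lemma
\ref{passage}(b), with a sufficiently small tolerance. On $\Omega$ all these
maxima are attained at interior points, and
\[
\Gamma_p(s)-\Gamma_p(0)\leq-\big(\tfrac12p^2+\tfrac18+2\beta\big)s .
\]
At a maximum point $x$ we have $w(t,x)=p$. By (\ref{HJ}), for almost every $t$,
\[
-\Gamma_p'(t)-\tfrac12p^2=-\delta v_x(t,x)+O(\eps).
\]
The left side has time average at least $\frac18+2\beta$, and it is bounded by
(\ref{gradbound}). Hence, for each $p\in\Pi$, it exceeds $\frac18+\beta$ on a
set of times of measure at least $c$.

Let $\mathcal S=\{(t,x)\in[0,s]\times\T:\delta v_x<-1/8\}$. We have shown that
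the image of $\mathcal S$ under $(t,x)\mapsto(t,w(t,x))$ has area at least
$c|\Pi|$. Since $|w_x|\leq K/\delta$, it follows that $|\mathcal S|\geq c\delta$
on $\Omega$. By invariance in $t$ and $x$,
\[
\PP\big(\delta v_x(0,0)<-1/8\big)=\frac{\mathbb E|\mathcal S|}{2\pi s}
\geq c\,\delta\,e^{-E/\eps^2}.
\]
This completes the proof of theorem \ref{main}(ii).

\subsubsection{Solving the two-particle problem and computing $\kappa$}

We turn to proposition \ref{kappa}. To see that $\kappa<\infty$, start from
$H=0$ and apply a constant control with $f\not\equiv0$. The function
$H(t,\cdot)$ cannot remain constant in $x$, since minimizers would then have
zero velocity, contradicting $\ddot\xi=f$. Switch the control off at a time
when $H(t,\cdot)$ is not constant. A non-constant periodic solution of the
unforced inviscid Burgers equation develops a shock. A translation and
(\ref{homog}) turn it into a shock of unit height at $(0,0)$.

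Next, let $H$ be admissible for $\kappa(r)$. Take characteristics $\xi_1,\xi_2$
ending at $0$ and $r$, with final velocities $H_x(0,0+)$ and $H_x(0,r-)$. Their
distance $\rho=\xi_2-\xi_1$ satisfies $\rho(0)=r$ and $\dot\rho(0)\geq1$. It
remains positive, because characteristics do not meet. Furthermore,
\[
|\ddot\rho|=|\langle\sigma(\xi_2)-\sigma(\xi_1),h\rangle|
\leq|h|\sqrt{2(\chi(0)-\chi(\rho))}.
\]
Let $(t_*,0]$ be the maximal interval on which $\dot\rho>0$. Then
$\dot\rho\to0$ along a sequence of times decreasing to $t_*$; if
$t_*=-\infty$, this is because $0<\rho\leq r$. By Cauchy--Schwarz,
\begin{equation}
\frac23\leq\int_{t_*}^0\dot\rho^{1/2}|\ddot\rho|\,dt\leq
\Big(4I(h)\int_0^r(\chi(0)-\chi(x))\,dx\Big)^{1/2}.  \label{CS}
\end{equation}
This is (\ref{kbound}); for $r=2\pi$ we use that $\chi$ has mean zero.

We now construct a symmetric pair $\pm\xi$ for which Cauchy--Schwarz is an
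equality. Let
\[
Q(x)=\int_0^x(\chi(0)-\chi(2s))\,ds=2\sum_k\chi_k\int_0^x\sin^2ks\,ds ,
\]
and solve $\dot\xi=Q(\xi)^{2/3}$ backwards from $\xi(0)=\pi$. As
$Q(x)\asymp x^3$ near zero, the solution exists on $(-\infty,0]$ and increases
from $0$ to $\pi$. Put
\[
q(t)=\tfrac23Q(\xi)^{1/3},\qquad h=q\,(\sigma(\xi)-\sigma(-\xi)),\qquad
\text{so that }f=2q\sum_k\chi_k\sin k\xi\,\sin kx .
\]
Then $f(t,\xi)=qQ'(\xi)=\ddot\xi$, so both $\xi$ and $-\xi$ solve the
Hamiltonian ODE. Moreover,
\[
\frac12|h|^2=q^2Q'(\xi)=\frac49\,\frac d{dt}Q(\xi).
\]
At the time when $2\xi=r$, the energy spent is $\frac49Q(r/2)$ and the relative
velocity is $2Q(r/2)^{2/3}$. After rescaling to unit relative velocity by
(\ref{homog}), the energy is $1/(18Q(r/2))$. This equals the right side of
(\ref{kbound}).

\subsubsection{Checking minimality\label{check}}

It remains to show that, under (\ref{LS}), the curves $\pm\xi$ are
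characteristics of an inviscid solution. We use a calibration. For $t<0$ let
\[
\Psi(t,x)=-C(t)\cos x+C_0(t),\qquad C=\dot\xi/\sin\xi,\qquad
\Delta=F-\Psi_t-\tfrac12\Psi_x^2 ,
\]
where $C_0$ is chosen such that $\Delta(t,\xi(t))=0$. Since
$\Psi_x(t,\xi)=\dot\xi$, we also have
\[
\Delta_x(t,\xi)=f(t,\xi)-\frac d{dt}\Psi_x(t,\xi)=0 .
\]
Regard $\Delta$ as a function of $s=\cos x\in[-1,1]$. Then
$\cos kx=\mathsf T_k(s)$, and the Chebyshev polynomials satisfy
$|\mathsf T_k''|\leq k^2(k^2-1)/3$ on $[-1,1]$. Using
$|\sin k\xi|\leq k\sin\xi$, we find
\[
\partial_s^2\Delta=C^2-2q\sum_k\chi_k\frac{\sin k\xi}k\,\mathsf T_k''(s)\geq
C^2-\frac23\,q\sin\xi\sum_{k\geq2}k^2(k^2-1)\chi_k .
\]
On the other hand $Q(\xi)\geq\frac23\chi_1\sin^3\xi$, so that
\[
C^2=\frac{3qQ(\xi)}{2\sin^2\xi}\geq q\chi_1\sin\xi .
\]
Under (\ref{LS}), $\Delta$ is therefore convex in $s$. It vanishes, with its
derivative, at $s=\cos\xi$. Hence $\Delta\geq0$. Along any curve $x(t)$ we get
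\[
\tfrac12\dot x^2+F\geq\tfrac12\dot x^2+\Psi_t+\tfrac12\Psi_x^2\geq
\frac d{dt}\Psi(t,x(t)),
\]
with equality for $x=\pm\xi$.

Let $H^n$ be the inviscid solution on $[-n,0]$ started from $\Psi(-n,\cdot)$.
By the last display, $H^n\geq\Psi$ for $t<0$, with equality along $\pm\xi$. It
follows that $H^n$ increases with $n$. By lemma \ref{riccati} the $H^n$ are
uniformly Lipschitz in $x$ for $t\geq-n+1$. They thus converge to an inviscid
solution $H$ on $(-\infty,0]$, with $H\geq\Psi$ and equality along $\pm\xi$
for $t<0$. The curves $\pm\xi$ attain the minimum in (\ref{LO}) for $t<0$, and
by continuity for $t=0$. Consequently
\[
H_x(t,\xi(t)-)-H_x(t,(-\xi(t))+)\geq2\dot\xi(t)\qquad\text{for all }t\leq0 .
\]
After a translation and the rescaling above, $H$ is admissible for $\kappa(r)$.
This completes the proof of proposition \ref{kappa}.

\subsection{Comments on increments and on further terms\label{comments}}

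\begin{proof}[Proof of corollary \ref{incr}]
By (\ref{scaling}), we have to estimate the probability that
$v(0,r)-v(0,0)>1$. If this inequality holds along the sequence in lemma
\ref{passage}(a), then (\ref{super}) shows that the limit is admissible for
$\kappa(r)$. The upper bound follows from (\ref{G1}) and (\ref{kbound}).

Assume (\ref{LS}). For $t<0$, the function $H(t,\cdot)$ of section \ref{check}
is semiconcave, and is touched from below by $\Psi(t,\cdot)$ at $\pm\xi(t)$. It
is therefore differentiable at these points. Given $E>\kappa(r)$, we can
translate and rescale it so that $I(h)<E$, $H(0,\cdot)$ is differentiable at
$0$ and $r$, and $H_x(0,r)-H_x(0,0)>1$. Take the event of lemma
\ref{passage}(b), with $s=0$ and a small tolerance. On this event,
(\ref{super}) gives $v(0,x+r)-v(0,x)>1$ for all $x$ in a fixed neighbourhood of
zero, and in particular for $x=0$. This proves the lower bound.
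\end{proof}

The rate in corollary \ref{incr} connects the two tails of the gradient. As
$r\downarrow0$ it is asymptotic to $1/(3Br^3)$, in agreement with
(\ref{right}) for $U=ar$. As $r\uparrow2\pi$ it tends to $1/(18\pi\chi(0))$,
the cost of a unit shock under (\ref{LS}).

Several questions remain open. The scaling suggests that the next term in
(\ref{left}) has order $a$, but its computation would require control of the
backward diffusion through the front. We do not know the exact range of forces
for which (\ref{kbound}) is an equality. Finally, our estimates are not uniform
in $\nu$, and so they do not describe the crossover from (\ref{left}) to the
algebraic tail of \cite{EKMS97,EV}.

\end{document}
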